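\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\err}{\mathfrak e}
\newtheorem{pro}{PROPOSITION}
\newtheorem{cor}{COROLLARY}
\newtheorem{lem}{LEMMA}
\newtheorem{thm}{THEOREM}
\newtheorem{rem}{REMARK}
\numberwithin{equation}{section}

\begin{document}

\title{Large gap asymptotics in critical $\beta$-ensembles\\ and the constant problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract } We study circular $\beta$-ensembles near a point where the equilibrium density vanishes to order $2k$ and the weight may have an algebraic singularity. For every $\beta>0$ and every $k\ge1$, we show that the gap probability has a universal double scaling limit, and we derive its large gap asymptotics, including the constant term. The constant consists of an explicit part and the logarithm of the critical partition function. When $\beta=2$ and $k=1$, the expansion reduces to the one known for the Fredholm determinant of the Painlev\'e II kernel. The proof is based on loop equations and needs no determinantal structure.

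\tableofcontents

\section{Introduction}

Consider $n$ points $e^{i\theta_j}$ on the unit circle with joint density proportional to
\begin{equation}\label{model}
\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^\beta\prod_{j=1}^n|1-e^{i\theta_j}|^{2\alpha}e^{-V_n(\theta_j)},\qquad \beta>0,\quad\alpha>-\tfrac12,
\end{equation}
where $V_n$ is real analytic. For $\beta=1,2,4$, these are the eigenvalues of invariant random matrices. When $\alpha=0$ and $V_n=0$, the local limit is the $\mathrm{Sine}_\beta$ process. At density $1/\pi$, its gap probability satisfies
\begin{equation}\label{dyson}
\ln \mathrm{Prob}[\mbox{no points in }(-s,s)]=-\frac\beta4s^2+\Big(\frac\beta2-1\Big)s+\frac14\Big(\frac\beta2+\frac2\beta-3\Big)\ln s+C_\beta+o(1)
\end{equation}
as $s\to\infty$; see Valk\'o and Vir\'ag \cite{VV}. The evaluation of terms such as $C_\beta$ is known as the \emph{constant problem}. Dyson's value $C_2=\frac1{12}\ln2+3\zeta'(-1)$ \cite{Dy} was proved in \cite{Eh,Kr}, and the cases $\beta=1,4$ in \cite{Eh2}. For general $\beta$, the constants in \eqref{dyson} and in the left tail of the Tracy-Widom law are obtained in the recent preprints \cite{G1,G2,G3}. All these results concern regular points of the spectrum.

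\subsection*{Critical unitary ensembles}

For $\beta=2$, a quadratic zero of the equilibrium density gives rise to the Painlev\'e II kernel \cite{BI,CKV}, which depends on $\alpha$ and on a scaling parameter $t$. For $\alpha=0$, Bothner and Its \cite{BoI} proved that its Fredholm determinant on $(-s,s)$ satisfies
\begin{equation}\label{BoI}
\ln\det[I-K^{P2}_{s}]=-\frac23s^6-ts^4-\frac12t^2s^2-\frac34\ln s-\ln F_{\rm TW}(t)-\frac16\ln2+3\zeta'(-1)+O(1/s),
\end{equation}
where $F_{\rm TW}$ is the Tracy-Widom distribution. Xu and Dai \cite{XD} expressed the determinant through the coupled Painlev\'e II system and solved the constant problem for all $\alpha>-\frac12$. Critical edge points are treated in \cite{CIK,DLXYZ}. These works confirm, in their respective cases, the Forrester-Chen-Eriksen-Tracy conjecture (see \cite{BoI,CET}) that a zero of order $\varkappa$ produces the decay $\exp(-Cs^{2\varkappa+2})$. They rely on Riemann-Hilbert problems, and hence on $\beta=2$.

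\subsection*{General $\beta$}

In the present paper, we solve the constant problem at interior critical points of \eqref{model}, for all orders of vanishing and all $\beta>0$. We are not aware of earlier large gap expansions at such points for any $\beta\ne2$, including $\beta=1,4$.

We use loop equations, as in Johansson \cite{Jo}, Borot and Guionnet \cite{BG} and Bourgade, Mody and Pain \cite{BMP}, together with changes of variables, as in \cite{BFG,Sh}. The expansions of \cite{BG} require an off-critical potential. Here the density varies over an unbounded number of scales, and the partition function is needed up to $o(1)$. Two ingredients make this possible. The first is a concentration inequality whose constants do not depend on the potential. The second is a M\"obius transformation that enlarges the critical window to macroscopic size. The rest of the spectrum then becomes a tall narrow peak, and our error terms involve only the \emph{reciprocal} of the density.

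\subsection{The critical ensembles}\label{sec:ens}

Throughout the paper,
\begin{equation}\label{par}
b=\frac\beta2,\qquad \kappa=1-\frac1b,\qquad Q=b\kappa^2=\frac\beta2+\frac2\beta-2,\qquad q=\frac\alpha b,\qquad \Delta=bq^2+(1-b)q .
\end{equation}
Up to an additive constant, $V_n(\theta)=\beta\int\ln|e^{i\theta}-e^{i\varphi}|\,\mu_n(d\varphi)$ for a unique signed measure $\mu_n$ of mass $n-\kappa+q$, which we call the \emph{background}. We identify measures with their densities. Substitute $x=X\tan(\theta/2)$ with any $X>0$. By the choice of the mass, all powers of $X^2+x_j^2$ cancel, and \eqref{model} becomes the density on $\R^n$ with partition function
\begin{equation}\label{Z}
Z(\mu_n)=\frac1{n!}\int_{\R^n}e^{b\V(\nu)}dx,\qquad \nu=\sum_{j=1}^n\delta_{x_j}+q\delta_0-\mu_n,\qquad \V(\nu)=\iint_{x\ne y}\ln|x-y|\,d\nu\,d\nu .
\end{equation}

Let $p(x)=\gamma x^{2k}+\cdots$ be a real polynomial with $k\ge1$ and $\gamma>0$. We say that the ensembles are \emph{critical of type $p$} if, in a variable $x=X_n\tan(\theta/2)$,
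\begin{equation}\label{crit}
\mu_n(x)=\frac{p_n(x)\,h_n(\theta)}{\pi(1+x^2/X_n^2)^{k+1}} .
\end{equation}
Here the $p_n$ are real polynomials of degree $2k$ tending to $p$, the functions $\ln h_n$ are real, periodic, and analytic and uniformly bounded in a fixed strip, and $h_n(0)=1$. The mass condition gives $X_n^{2k+1}\asymp n$. This is the usual multiple scaling regime at a single zero of order $2k$, and the lower coefficients of $p$ are the scaling parameters. The polynomial $p$ may take negative values, so both sides of the phase transition are included.

The \emph{standard ensemble} has $p_n=p$ and $h_n=1$, with $X_n$ determined for large $n$ by the mass. Its potential is a trigonometric polynomial of degree $k$, as in \cite{PS}. For $p=4x^2+t$, it is the Gross-Witten-Wadia model at the Painlev\'e II point.

\section{Statement of results}

\subsection{The double scaling limit and the critical partition function}

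\begin{thm}\label{thm1}
Let $\beta>0$ and $\alpha>-\frac12$. For critical ensembles of type $p$, the point processes $\sum_j\delta_{x_j}$ converge in law to a limit which depends only on $\beta,\alpha,p$. For every $s>0$, the probability $P_n(s)$ that $(-s,s)$ contains no $x_j$ converges to the corresponding probability $P(s;p)$ of the limit, and $P(s;p)>0$.
\end{thm}

To normalize the partition function, set $\Theta(x)=\int_0^xp$ and
\begin{equation}\label{S}
S(\mu)=\int\mu\,(\ln|\pi\mu|-1),\qquad S_0(p)=2\!\!\sum_{p(a)=0,\ \Im a>0}\!\!\Im\Theta(a),\qquad f_b=\ln\frac{\pi(2b)^b}{\Gamma(1+b)} .
\end{equation}
Zeros are always counted with multiplicity. For the standard ensemble, define
\begin{equation}\label{tau}
\ln\tau_n=\ln Z(\mu_n)-nf_b-\tfrac12\ln b-(b-1)\big(S(\mu_n)-S_0(p)\big)-Q\Big((k+1)^2\ln\frac{X_n}2+\ln\gamma\Big).
\end{equation}

\begin{thm}\label{thm2}
The limit $\tau(p)=\lim_n\tau_n$ exists in $(0,\infty)$. As $t\to+\infty$,
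\begin{equation}\label{tauinf}
\ln\tau(p+t)=(b-1)S_0(p+t)-Q\sum_{i,j=1}^k\ln|a_i-\bar a_j|+\Delta\ln(p(0)+t)+m_{b,\alpha}+O\big(t^{-1-\frac1{2k}}\big),
\end{equation}
where $a_1,\dots,a_k$ are the zeros of $p+t$ in the upper half plane and
\[
m_{b,\alpha}=\lim_{n\to\infty}\Big[\sum_{j=0}^{n-1}\ln\frac{\Gamma(1+2\alpha+jb)\Gamma(1+jb)}{\Gamma(1+\alpha+jb)^2}-bq^2\ln\frac n2\Big].
\]
\end{thm}

\subsection{Large gap asymptotics}

Define polynomials $c_j=c_j(s)$ and a function $g$, analytic off $\{x\in\R:|x|\ge s\}$, by
\begin{equation}\label{g}
\Theta(s\cos\varphi)=\sum_{j=0}^{2k+1}c_j\cos j\varphi,\qquad g(s\cos\varphi)=\sum_{j=1}^{2k+1}c_j\sin j\varphi,\qquad 0<\Re\varphi<\pi .
\end{equation}
Let $B(v)$ be the Taylor polynomial of degree $k$ of $\sqrt{1-v}$. On $[0,1]$ we have $B\ge B(1)=4^{-k}\binom{2k}k$, and we write $\ln B(\cos^2\theta)=\sum_{j\in\mathbb Z}L_je^{2ij\theta}$. Finally, with $\gamma_E$ denoting Euler's constant, let
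\begin{equation}\label{chi}
\chi_b=b\Big(\frac1{12}-\zeta'(-1)\Big)+\frac{\gamma_E}{12b}-\frac14\ln(2\pi b^2)+\sum_{j\ge1}\Big[\ln\frac{\Gamma(1+jb)}{\sqrt{2\pi jb}\,(jb/e)^{jb}}-\frac1{12jb}\Big].
\end{equation}
This is a constant of Barnes double gamma type, and $\chi_1=\zeta'(-1)$. Our main result is as follows.

\begin{thm}\label{thm3}
For $\beta>0$, $\alpha>-\frac12$ and every $p$ as above, we have, as $s\to+\infty$,
\begin{equation}\label{main}
\ln P(s;p)=-\frac b2\sum_{j=1}^{2k+1}jc_j^2+2\alpha g(0)+(b-1)\!\sum_{g'(a)=0}\!g(a)+\Lambda\ln s+K-\ln\tau(p)+O(1/s),
\end{equation}
where
\begin{align*}
\Lambda={}&\frac{(2k+1)(Q-1)}4-Qk^2-bq^2-2k(b-1)q,\\
K={}&3\chi_b+\frac{1-13Q}{12}\ln2+\frac{Q-1}4\ln\gamma+\frac{3Q-1}4\ln B(1)\\
&+Q\Big[\sum_{j\ge1}jL_j^2-\big(k+\tfrac12\big)L_0-k(k+1)\ln2\Big]\\
&-bq^2\ln2-(b-1)q\big[\ln\gamma+L_0+(2k+1)\ln2\big].
\end{align*}
\end{thm}

\begin{cor}\label{cor}
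At the Painlev\'e II point $p=4x^2+t$, we have for all $t\in\R$ and $\beta>0$
\begin{align*}
\ln P(s;p)={}&-b\Big(\frac23s^6+ts^4+\frac12t^2s^2\Big)+(2\alpha+b-1)\Big(\frac23s^3+ts\Big)+\frac23(b-1)(2s^2+t)^{3/2}\\
&-\Big(\frac{Q+3}4+bq^2+2(b-1)q\Big)\ln s-\ln\tau(p)+3\chi_b-\Big(\frac16+\frac{4Q}3+bq^2\Big)\ln2\\
&-Q\ln(1+\sqrt2)-2(b-1)q\ln(2+2\sqrt2)+O(1/s).
\end{align*}
\end{cor}

\begin{rem}
Let $\beta=2$, $\alpha=0$ and $p=4x^2+t$. Then $\tau_n=e^{-\lambda}D_n$, where $D_n$ is the $n\times n$ Toeplitz determinant with symbol $e^{2\sqrt\lambda\cos\theta}$, $n=2X_n^3+tX_n/2$ and $2\sqrt\lambda=n-tX_n$. Hence $\tau=F_{\rm TW}(t)$ by \cite{BDJ}, and the expansion in Corollary \ref{cor} is exactly the right side of \eqref{BoI}. For $\beta=2$ and general $\alpha$, the terms depending on $s$ agree with \cite{XD}, where the constant is normalized at $t=-\infty$.
\end{rem}

\begin{rem}
Setting formally $k=0$, $p=1$, $\alpha=0$ and $\tau=1$ in \eqref{main} gives \eqref{dyson}, with the known constants for $\beta=1,2$. Two features appear only when $k\ge1$ and $\beta\neq2$. The expansion contains a non-polynomial algebraic term, such as $(2s^2+t)^{3/2}$. Also, $\Lambda$ contains the term $-Qk^2$, which would be missed by substituting the number of displaced particles into \eqref{dyson}.
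\end{rem}

\begin{rem}
We do not treat ensembles with soft edges. For $\beta\ne2$, the function $\tau$ is given by the limit \eqref{tau}; we do not claim a closed formula or a Painlev\'e equation for it.
\end{rem}

Section \ref{sec:conc} contains the concentration inequality. In Section \ref{sec:loop}, we analyze the loop equations for backgrounds with a narrow peak. Theorem \ref{thm1} is proved in Section \ref{sec:limit}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{sec:gap}.

\section{A concentration inequality for arbitrary weights}\label{sec:conc}

We use the discrete Pr\'ekopa-Leindler inequality of Klartag and Lehec, in the form \cite[Theorem 1.2]{HKS}: if nonnegative functions on $\mathbb Z^m$ satisfy
\[
f_1(u)f_2(v)\le f_3\big(\lfloor\tfrac{u+v}2\rfloor\big)f_4\big(\lceil\tfrac{u+v}2\rceil\big)\quad\mbox{for all }u,v,
\]
with coordinatewise rounding, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. Deriving concentration from an inequality of this kind is an idea of Maurey \cite{Ma}. Discrete log-concavity is used in another way for variance bounds in \cite{Zh}.

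For $\Im w>0$, let $d_w(x,y)=\frac{|x-y|\Im w}{|x-w||y-w|}$. This is a chordal metric on $\R\cup\{\infty\}$, and $d_w\le1$.

\begin{lem}\label{conc}
Let $x_1,\dots,x_n$ have a law proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_j\omega(dx_j)$, where $\omega$ is a locally finite measure on $\R$. If $f$ is real and $1$-Lipschitz for $d_w$ on the support of $\omega$, then $F=\sum_jf(x_j)$ satisfies
\[
\ln\E e^{t(F-\E F)}\le\pi|t|+2t^2/\beta,\qquad t\in\R .
\]
\end{lem}

\begin{proof}
Extend $f$ to $\R\cup\{\infty\}$ with the same Lipschitz constant. By truncation and weak approximation, we may assume that $\omega$ has finite support. Encode a configuration $U$ by its counting function $N_U$ on that support.

Given configurations $U_1,U_2$, order their $2n$ points with multiplicity, and let $U_3,U_4$ consist of the points of even and of odd rank. Their counting functions are the floor and the ceiling of $(N_{U_1}+N_{U_2})/2$. The two pairs carry the same product of weights $\omega$. Put $D=N_{U_1}-N_{U_2}$ and $D_0=N_{U_4}-N_{U_3}$, so that $D_0\in\{0,1\}$ is the parity of $D$.

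For $\delta>0$, integration by parts gives
\[
\iint\ln(|x-y|+\delta)\,dD(x)\,dD(y)=-\frac12\iint\frac{(D(x)-D(y))^2}{(|x-y|+\delta)^2}dx\,dy .
\]
Apply the parallelogram law to the quadratic form on the left, and let $\delta\to0$. If $v(U)=\prod_{i<j}|x_i-x_j|$, we get
\[
\ln\frac{v(U_3)v(U_4)}{v(U_1)v(U_2)}=\frac18\iint\frac{(D(x)-D(y))^2-(D_0(x)-D_0(y))^2}{(x-y)^2}dx\,dy\ge\frac I8,
\]
where $I=\iint(|D(x)-D(y)|-1)_+^2(x-y)^{-2}dx\,dy$.

Let $\mathsf p$ be the Poisson kernel at $w$. Then $|f'|\le\pi\mathsf p$, $\int f'=0$, and $\pi^2\mathsf p(x)\mathsf p(y)\le(x-y)^{-2}$. By the Cauchy-Schwarz inequality,
\[
|F(U_1)-F(U_2)|=\Big|\int f'D\Big|\le\pi\iint|D(x)-D(y)|\,\mathsf p(x)\mathsf p(y)\,dx\,dy\le\pi+\sqrt I .
\]
Since $|t|\sqrt I-\beta I/8\le2t^2/\beta$, the discrete inequality yields $\E e^{tF}\,\E e^{-tF}\le e^{\pi|t|+2t^2/\beta}$. Jensen's inequality completes the proof.
\end{proof}

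\section{Loop equations for backgrounds with a narrow peak}\label{sec:loop}

\subsection{The loop equation}

We treat two gases on $\mathbb T=\R/2\pi\mathbb Z$ together. The second will describe the ensemble conditioned on a gap.
\begin{itemize}
\item[(I)] $\theta_j\in\mathbb T$, $\ \xi=\sum_j\delta_{\theta_j}$, $\ \iota=1$, $\ \mathcal M=\{0\}$, $\ \hat q=q$, $\ \varpi(z)=\cos(z/2)$.
\item[(II)] $\theta_j\in(0,\pi)$, $\ \xi=\sum_j(\delta_{\theta_j}+\delta_{-\theta_j})$, $\ \iota=\frac12$, $\ \mathcal M=\{0,\pi\}$, $\ \hat q=-\kappa/2$, $\ \varpi(z)=\cos z$.
\end{itemize}
Let $\psi$ be real analytic, and even in case (II), such that $\nu=\xi+\hat q\sum_{a\in\mathcal M}\delta_a-\psi\,d\theta$ has mass zero. The gas has partition function $\mathcal Z(\psi)=\frac1{n!}\int e^{\iota b\V(\nu)}d\theta$, where $\V$ is now formed with the distance $|e^{i\theta}-e^{i\varphi}|$. Put $\hat\Delta=b\hat q^2+(1-b)\hat q$, which equals $\Delta$ in case (I) and $3Q/4$ in case (II).

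Let $k_z(\theta)=\frac12\cot\frac{\theta-z}2$ and $W(z)=\int k_z\,d\nu$. For $\Im z>0$,
\begin{equation}\label{four}
k_z(\theta)=\frac i2+i\sum_{j\ge1}e^{ij(z-\theta)},\qquad W(z)=i\sum_{j\ge1}\nu_je^{ijz},\qquad\nu_j=\int e^{-ij\theta}d\nu .
\end{equation}
Write $\eta=\min(|\Im z|,1)$, and $\|\cdot\|_l$ for the $L^l$ norm of a random variable. For every $\psi$,
\begin{equation}\label{fluct}
\|W(z)-\E W(z)\|_l\le C_l/\eta .
\end{equation}
In case (I), this follows from Lemma \ref{conc} in the variable $\tan(\theta/2)$, since $k_z$ has Lipschitz constant $1/\sinh\Im z$ for $d_{\tan(z/2)}$. In case (II), use the variable $\cos\theta$, in which the gas has the form required by the lemma; see \eqref{double}. We have $k_z(\theta)+k_z(-\theta)=\sin z/(\cos z-\cos\theta)$. The distance $\delta$ from $\cos z$ to $[-1,1]$ is at least a constant times $\eta|\sin z|$, and this function has Lipschitz constant at most $9|\sin z|/\delta$ for $d_{\Re\cos z+i\delta}$.

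Below, an upper sign refers to the upper half plane and a lower sign to the lower one. Set
\[
\langle u,G\rangle=\frac1{2\pi i}\Big(\int_\Gamma-\int_{\bar\Gamma}\Big)uG\,dz,
\]
where $\Gamma$ runs over one period above $\R$, and both curves go from left to right. For periodic $u$ analytic near $\R$, comparison of Fourier series gives
\begin{equation}\label{pair}
\int u\,d\nu=\langle u,W\rangle,\qquad\iint(u(\theta)-u(\varphi))k_\varphi(\theta)\,d\nu\,d\nu=-\langle u,W^2\rangle .
\end{equation}
The double integral includes the diagonal, where the integrand is $u'$.

Call such a $u$ a \emph{field} if $u(0)=0$ in case (I), or if $u$ is odd in case (II). Move the particles and the background along the flow of a real field, so that $\partial_\lambda\psi=-(u\psi)'$. By \eqref{pair}, the derivative of $\iota b\V(\nu)$ plus the logarithm of the Jacobian is
\begin{equation}\label{A}
\mathcal Au=\iota\Big[-b\langle u,G\rangle+(1-b)\int u'\psi-\hat\Delta\sum_{a\in\mathcal M}u'(a)\Big],\qquad G=W^2-\kappa W' .
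\end{equation}
Let $\partial_u=\sum_ju(\theta_j)\partial_{\theta_j}$. For a $C^1$ observable $F$, a change of variables gives
\begin{equation}\label{dlambda}
\partial_\lambda\ln\mathcal Z=\E\,\mathcal Au,\qquad\partial_\lambda\E F=\mathrm{Cov}(F,\mathcal Au)+\E(\partial_\lambda+\partial_u)F .
\end{equation}
Moving the background alone changes $\iota b\V(\nu)$ at the rate $\iota b\langle u,\pm2\pi i\psi W\rangle$. Subtracting this from \eqref{A}, and setting $M=W\pm i\pi\psi$, we obtain the loop equation
\begin{equation}\label{loop}
\E[F\,\mathcal Lu+\partial_uF]=0,\qquad\mathcal Lu=-\iota b\langle u,M^2-\kappa M'\rangle-\iota\hat\Delta\sum_{a\in\mathcal M}u'(a).
\end{equation}
By linearity, it also holds for complex fields.

\subsection{Estimates for regular backgrounds}

For $0<\varepsilon\le1$, put
\[
r(z)=\varepsilon+|\varpi(\Re z)|,\qquad\Omega_c=\{|\Im z|\le c\,r(z)\},\qquad\Gamma_c=\{\Im z=c\,r(z)\}.
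\]
We call $\psi$ \emph{regular}, with constants $A$ and $N$, if for some $\varepsilon$ the following hold:
\begin{itemize}
\item[(a)] $\psi$ is analytic and zero free in $\Omega_{1/A}$, and $|\psi'/\psi|\le A/r$ there;
\item[(b)] $\psi(\theta)\le A\psi(\theta')$ for real $\theta,\theta'$ with $r(\theta)=r(\theta')$;
\item[(c)] $\psi\ge Nr^{-2}$ on $\R$.
\end{itemize}
In this section, constants depend only on $\beta,\alpha,A$ and the indices $l,m$, and $c$ is a small constant of this kind. In particular, they do not depend on $n$ or $\varepsilon$.

Properties (a) and (b) hold whenever $\psi$ is analytic in some $\Omega_c$ and $|\psi|$ is comparable there to a doubling function of $r$, by the gradient estimate for the harmonic function $\ln|\psi|$. They are also preserved by convex combinations with the same $\varepsilon$, after enlarging $A$, because $\arg\psi$ is small in $\Omega_c$.

Write $\psi'/\psi=a_++a_-$, where $a_\pm$ contains the positive, respectively negative, frequencies. By (a) and (b), $\ln\psi$ differs by $O(1)$ from a Lipschitz function of $\ln r$. It is therefore bounded in BMO, and
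\begin{equation}\label{bmo}
|a_\pm(z)|\le C/\eta\qquad\mbox{for }\pm\Im z>0 .
\end{equation}
We measure errors by
\[
J=\int_{\mathbb T}\frac{d\theta}{r^2\psi},\qquad\err(z)=\int_{\mathbb T}\frac{d\theta}{(\eta+r(\theta))\,r(\theta)^2\psi(\theta)}\le\frac J\eta .
\]
Finally, put $G_*=\kappa^2(a_\pm^2-a_\pm')+\mathcal C$, where $\mathcal C=0$ in case (I) and $\mathcal C(z)=1/(4b\sin^2z)$ in case (II).

\begin{pro}\label{pro1}
Let $\psi_1$ be regular with $N$ sufficiently large, let $\psi_0$ be the constant with the same mass, and let $\psi=(1-\lambda)\psi_0+\lambda\psi_1$, $0\le\lambda\le1$. Then
\begin{equation}\label{bloch}
\|W(z)\|_l\le C_l/\eta\qquad(z\notin\R).
\end{equation}
If $F$ is a real $C^1$ function of $\nu_1,\dots,\nu_m$, bounded by $1$ together with its gradient, then on $\Gamma_{4c}$
\begin{equation}\label{gauss}
|\E(G-G_*)|\le C\,\err/r,\qquad|\E F(G-G_*)|\le C_m(1+\err)/r .
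\end{equation}
\end{pro}

We need an elementary fact about Riccati inequalities.

\begin{lem}\label{ric}
Let $f,y$ be analytic in $|z-z_0|\le\varrho$, with $|y|\le C|y(z_0)|$ and $|f^2-\kappa f'-y^2|\le C(|y(z_0)|/\varrho+1/\varrho^2)$. Then $\min_\pm|f(z_0)\pm y(z_0)|\le C'/\varrho$.
\end{lem}

\begin{proof}
Scale to $z_0=0$ and $\varrho=1$, and put $Y=1+|y(0)|$. Let $\mathsf m$ be the maximum of $(1-|z|)|f(z)|$. Cauchy's estimate at a maximum point gives $\mathsf m^2\le4|\kappa|\mathsf m+CY^2$. Hence $\mathsf m\le CY$ and $|f'(0)|\le CY$, so $|f-y||f+y|\le CY$ at $0$. The larger factor is at least $|y(0)|$, so the smaller one is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro1}]
By (c), $\psi_0\ge N/(C\varepsilon)$. Hence $J\le C/N$ for all $\lambda$. Also $r\psi\ge1/(CJ)$, by (a). It suffices to consider $\Im z>0$.

\emph{Step 1: analytic continuation.} Let $T=\E(M^2-\kappa M')$. By \eqref{loop}, $\langle u,T\rangle=0$ for $u=(1-\varpi^2)e^{ijz}$, $j\in\mathbb Z$. In case (II), the even part of $u$ contributes zero because $T$ is even. Thus $(1-\varpi^2)T$ has the same Fourier series just above and just below $\R$, and continues analytically across $\R$. Fields with simple zeros on $\mathcal M$ then give
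\begin{equation}\label{pole}
T(z)=\frac{\hat\Delta}{b(z-a)^2}+O\Big(\frac1{z-a}\Big),\qquad z\to a\in\mathcal M .
\end{equation}
By \eqref{fluct}, the function $f=\E M$ satisfies $f^2-\kappa f'=T+O(\eta^{-2})$.

\emph{Step 2: the case $\lambda=0$.} Here $T+\pi^2\psi^2=O(e^{-|\Im z|})$ at infinity. By Liouville's theorem, \eqref{pole}, and evenness in case (II), the function $(1-\varpi^2)(T+\pi^2\psi^2)$ is a constant depending only on $\hat\Delta/b$. Lemma \ref{ric}, with $\varrho=\eta/2$, shows that $f$ is within $C/\eta$ of $i\pi\psi$ or of $-i\pi\psi$. Where $\eta\psi$ is large, the alternatives exclude each other, and the first holds by continuity from $i\infty$. Elsewhere, either alternative gives $|f-i\pi\psi|\le C/\eta$. This proves \eqref{bloch} for $\lambda=0$.

\emph{Step 3: inversion of the loop equation.} Let $\delta$ be the maximum of $r|\E W|$ between $\Gamma_{c/2}$ and $\Gamma_{8c}$. For $z$ on or above $\Gamma_{2c}$, take the field $u_z=K_z/\psi$, where
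\[
K_z(w)=k_z(w)-k_z(0)\ \mbox{ in case (I)},\qquad K_z(w)=\tfrac12\big(k_z(w)-k_z(-w)\big)\ \mbox{ in case (II)}.
\]
On $\Gamma_c\cup\bar\Gamma_c$ we have $|K_z(w)|\le C/(\eta+r(w))$. With $H=W-\kappa a_\pm$,
\[
M^2-\kappa M'=\big[-\pi^2\psi^2+i\pi\kappa\psi(a_+-a_-)\big]\pm2\pi i\psi H+G .
\]
The bracket is analytic across $\R$ and does not contribute to \eqref{loop}. The function $H$ is analytic in both half planes, vanishes at $\pm i\infty$, and is odd in case (II). So $\langle K_z,\pm H\rangle=H(z)$ by the residue theorem. On $\Gamma_c$, \eqref{fluct} and Cauchy's estimate give $\|G\|_l\le C_l(1+\delta)^2/r^2$. For $a\in\mathcal M$ we have $r(a)\asymp1$, so $|u_z'(a)|\le C\err(z)$. Therefore
\begin{equation}\label{inv}
H(z)=-\frac{\mathcal Lu_z}{2\pi i\iota b}+\mathcal R(z),\qquad\|\mathcal R(z)\|_l\le C_l(1+\delta)^2\err(z).
\end{equation}

\emph{Step 4: proof of \eqref{bloch}.} Suppose that $(1+\delta)^2J\le1$. The constants in this step do not depend on $\delta$. By \eqref{inv}, \eqref{loop} and \eqref{bmo}, $|\E W|\le C/\eta$ on and above $\Gamma_{2c}$. Hence $|T+\pi^2\psi^2|\le C|\psi|/r$ on $\Gamma_{4c}$. The function
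\[
\Phi=(\varepsilon^2+\varpi^2)^{1/2}(1-\varpi^2)(T+\pi^2\psi^2)/\psi
\]
is analytic in $\Omega_{4c}$ by Step 1, and its first factor is comparable to $r$. By the maximum principle, $|\Phi|\le C$. By \eqref{pole}, this improves to $|\Phi(z)|\le C(|z-a|+1/\psi(a))$ near $a\in\mathcal M$. Consequently,
\[
|T+\pi^2\psi^2|\le C(|\psi|/\eta+1/\eta^2)\qquad\mbox{in }\Omega_{4c}\setminus\R .
\]
Apply Lemma \ref{ric} as in Step 2, fixing the sign along vertical segments from $\Gamma_{2c}$. This gives $|\E W|\le C/\eta$ below $\Gamma_{2c}$ as well.

We have shown that $(1+\delta)^2J\le1$ implies \eqref{bloch}, and in particular $\delta\le C_0$. By Step 2, we may also assume $\delta\le C_0$ at $\lambda=0$. Choose $N$ so large that $(2+C_0)^2J\le1$ for all $\lambda$. As $\delta$ is continuous in $\lambda$, it never exceeds $C_0$, and \eqref{bloch} follows.

\emph{Step 5: proof of \eqref{gauss}.} Let $z$ lie between $\Gamma_{3c}$ and $\Gamma_{5c}$. Since $u_z$ vanishes on $\mathcal M$, an analytic $h$ satisfies
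\[
\partial_{u_z}\int h\,d\nu=\int K_zh'\,d\theta+\langle K_zh'/\psi,W\rangle .
\]
Evaluate the first term by \eqref{four}, and estimate the second on $\Gamma_c\cup\bar\Gamma_c$. For $h=e^{\mp ij\theta}$ and $h=k_z$, we get
\[
\|\partial_{u_z}F\|_l\le C(1+\err),\qquad\|\partial_{u_z}H(z)-2\pi i\iota b\,\mathcal C(z)\|_l\le C\err/r .
\]
Here we used that $\int K_zk_z'$ equals $0$ in case (I), and $-\pi i\sum_{j\ge1}je^{2ijz}=\pi i/(4\sin^2z)$ in case (II). Multiply \eqref{inv} by $F$ and by $FH(z)$, and use \eqref{loop}:
\[
|\E FH|\le C(1+\err),\qquad|\E F(H^2-\mathcal C)|\le C(1+\err)/r .
\]
For $F=1$, the same bounds hold with $\err$ in place of $1+\err$. Since $G-G_*=2\kappa a_+H-\kappa H'+H^2-\mathcal C$, Cauchy's estimate and \eqref{bmo} give \eqref{gauss}.
\end{proof}

We record a consequence of \eqref{bloch}. If $f\in C^2(\mathbb T)$ is supported in an arc of length $\varrho\le2\pi$, then
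\begin{equation}\label{HS}
\Big\|\int f\,d\nu\Big\|_l\le C_l\sum_{j=0}^2\varrho^j\|f^{(j)}\|_\infty .
\end{equation}
Indeed, let $\tilde f$ be $f(x)+iyf'(x)$, cut off smoothly at $|y|\asymp\varrho$. By the Cauchy-Pompeiu formula, $|\int f\,d\nu|\le\frac1\pi\iint|\bar\partial\tilde f||W|$, and $|\bar\partial\tilde f|$ is at most $C|y|/\varrho^2$ times the sum in \eqref{HS}.

\subsection{Partition functions and comparison of backgrounds}

For real $f=\sum f_je^{ij\theta}$, put $\mathcal D(f)=\sum_{j\ge1}j|f_j|^2$. Let $\Delta'=\Delta$ in case (I) and $\Delta'=\hat\Delta-\frac14=\frac{3Q-1}4$ in case (II), and set
\[
\mathcal F(\psi)=\iota\Big[(b-1)S(\psi)+Q\,\mathcal D(\ln\psi)+\Delta'\sum_{a\in\mathcal M}\ln(\pi\psi(a))\Big].
\]

\begin{pro}\label{pro2}
In the setting of Proposition \ref{pro1}, suppose that $\psi_1\ge Nr^{-4}$. Then
\[
\ln\mathcal Z(\psi_1)-\mathcal F(\psi_1)=\ln\mathcal Z(\psi_0)-\mathcal F(\psi_0)+O(1/N).
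\]
\end{pro}

\begin{proof}
The linear path is generated by the field $u=\psi^{-1}\int_0^z(\psi_0-\psi_1)$. We have $\partial_\lambda\ln\psi=-u'-u\psi'/\psi$, and hence
\begin{gather*}
\int u'\psi=-\partial_\lambda S(\psi),\qquad u'(a)=-\partial_\lambda\ln\psi(a)\quad(a\in\mathcal M),\\
\langle u,a_\pm^2-a_\pm'\rangle=-\frac1{2\pi i}\int(a_+-a_-)\,\partial_\lambda\ln\psi=-\partial_\lambda\mathcal D(\ln\psi).
\end{gather*}
In case (II), also $\langle u,\mathcal C\rangle=-\frac1{4b}\sum_au'(a)$. So \eqref{A}, with $G$ replaced by $G_*$, equals $\partial_\lambda\mathcal F(\psi)$.

On $\Gamma_{4c}$ we have $|u\psi|\le C\psi_0$, since both backgrounds have mass $2\pi\psi_0$. By \eqref{gauss} and $\err\le J/\eta$, the error in $\partial_\lambda\ln\mathcal Z$ is at most $C\psi_0J^2$. Now $\int_0^1\psi^{-2}d\lambda=1/(\psi_0\psi_1)$, so Minkowski's inequality gives
\[
\psi_0\int_0^1J^2d\lambda\le\Big(\int_{\mathbb T}\frac{d\theta}{r^2\sqrt{\psi_1}}\Big)^2\le\frac{4\pi^2}N.\qedhere
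\]
\end{proof}

\begin{pro}\label{pro3}
In case (I), let $\psi,\tilde\psi$ be regular with the same mass and the same $\varepsilon$, and with $N$ sufficiently large. Suppose that
\[
(r^2\psi)(\theta')\le A\,(r^2\psi)(\theta)\quad\mbox{for }|\theta'|\le|\theta|\le\pi,
\]
and that $A^{-1}\le|\tilde\psi/\psi|\le A$ and $|\tilde\psi/\psi-1|\le\delta r^{-1/2}$ in $\Omega_{1/A}$. Then $|\E_{\tilde\psi}F-\E_\psi F|\le C_m\delta$ for $F$ as in Proposition \ref{pro1}.
\end{pro}

\begin{proof}
The segment from $\psi$ to $\tilde\psi$ consists of regular backgrounds. On $\Gamma_{4c}$, the hypotheses give $|\int_0^z(\tilde\psi-\psi)|\le C\delta r^{1/2}|\psi|$, so the generating field satisfies $|u|\le C\delta r^{1/2}$. By (c), $\err\le C\ln(4/r)$ there. Moreover, $(\partial_\lambda+\partial_u)\nu_j=-ij\langle ue^{-ijz},W\rangle$. By \eqref{bloch} and \eqref{gauss}, both terms of $\partial_\lambda\E F$ in \eqref{dlambda} are at most $C_m\delta\int r^{-1/2}\ln(4/r)\,d\theta\le C_m\delta$.
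\end{proof}

\section{The double scaling limit: proof of Theorem \ref{thm1}}\label{sec:limit}

We fill in the critical window by a fixed perturbation, and then flatten the background far from the window. This reduces the problem to the ensemble \eqref{model} with $V_n=0$. For that ensemble, the process $\{n\theta_j\}$ converges in law for all $\beta>0$ and $\alpha>-\frac12$; see Li and Valk\'o \cite{LV}.

In this section, $x=L_0\tan(\theta/2)$, where $L_0$ is a large constant. If a background $\mu$ on $\R$ has density $\hat\mu$ in $\theta$, then \eqref{Z} is the gas (I) with $\psi=\hat\mu+\kappa/2\pi$. For $\varepsilon=L_0/Y$ and small $c$, the image of $\Omega_c$ lies in
\[
\mathcal U=\{|\Im x|\le c'(L_0+|\Re x|)\}\cup\{|x|\ge Y/c'\},\qquad c'=O(\sqrt c),
\]
and $L_0+\min(|x|,Y)\asymp L_0/r$.

\emph{Step 1: filling the window.} Let
\[
\upsilon(x)=\frac\gamma\pi L_0^{2k}\,\frac{1-x^2/L_0^2}{(1+x^2/L_0^2)^2},\qquad\rho=\frac p\pi+\upsilon .
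\]
The function $y^{2k}+(1-y^2)/(1+y^2)^2$ is positive on $\R$. Hence, uniformly for large $L_0$, we have $|\rho|\asymp(L_0+|x|)^{2k}$, with $\arg\rho$ small, in the first part of $\mathcal U$. The measure $\upsilon\,dx$ is a multiple of $\cos\theta\,d\theta$. So the gas with background $\mu_n$ is the gas with background $\mu_n+\upsilon$, reweighted by $e^{C\Re\nu_1}$, where $C$ does not depend on $n$.

\emph{Step 2: flattening.} For $L_0\le L\le2X_n$, put $\phi=(1+(x/L)^{2k+2})^{-1}$, $D=A_0L^{2k}$, and
\[
\rho_L=\rho\,\phi+D(1-\phi)(1+a_L\phi),\qquad\mu^L=\frac{\rho_L}{1+x^2/Y^2}.
\]
We choose $a_L$ so that $\int(\rho_L-D)\,dx=0$. If the constant $A_0$ is large, then $\int(\rho-D)\phi<0$, and so $0<a_L\le C$. We choose $Y$ so that $\mu^L$ has mass $n-\kappa+q$. Then $Y\asymp n/L^{2k}\ge L/C$.

Both terms of $\rho_L$ are nonnegative on $\R$, and $\rho_L-D=O(DL^2/x^2)$. For small $c'$, it follows that $|\rho_L|\asymp\min(L_0+|x|,L)^{2k}$ in $\mathcal U$. Therefore
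\[
|\hat\mu^L|\asymp L_0r^{-2}\min(L_0/r,L)^{2k}\qquad\mbox{in }\Omega_c .
\]
By \eqref{crit}, the same estimate holds for $\mu_n+\upsilon$ with $L=X_n$ and $n$ large. All these backgrounds are thus regular, with $A$ independent of $L_0,L,n$ and $N\asymp L_0^{2k+1}$. Fix $L_0$ so that Propositions \ref{pro1} and \ref{pro3} apply.

For $|x|\le L$ in $\mathcal U$, we have $\mu^L/\rho=1+O(|x|/L)$. Hence
\[
|\mu^{2L}/\mu^L-1|\le C\min(1,|x|/L)\le C(Lr)^{-1/2}.
\]
Similarly, $|(\mu_n+\upsilon)/\mu^L-1|\le C(Lr)^{-1/2}+o(1)$ when $X_n\le L\le2X_n$. Apply Proposition \ref{pro3} along $L,2L,4L,\dots$ and sum the geometric series:
\begin{equation}\label{chain}
\limsup_{n\to\infty}|\E_{\mu_n+\upsilon}F-\E_{\mu^L}F|\le C_mL^{-1/2}.
\end{equation}

\emph{Step 3: the limit for fixed $L$.} Let $\mu^\circ=D/(1+x^2/Y_\circ^2)$, where $\pi DY_\circ=n-\kappa+q$, and let $\mu^\flat=\mu^\circ+(\rho_L-D)$. As $n\to\infty$, we have $Y_\circ/Y\to1$ and $\mu^\flat/\mu^L\to1$ uniformly in $\mathcal U$. By Proposition \ref{pro3}, we may replace $\mu^L$ by $\mu^\flat$ in \eqref{chain}.

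The background $\mu^\circ$ is regular. Its gas is \eqref{model} with $V_n=0$, written with $X=Y_\circ$, so it converges locally in $x$ by \cite{LV}. For smooth $f$ on $\mathbb T$, we have $\int f\,d\nu=\int(f-f(\pi))\,d\nu$. Cutting off the last integrand within distance $\varrho$ of $\pi$ changes the integral by $O(\varrho)$ in $L^2$, by \eqref{HS}. Thus the variables $\int f\,d\nu$ converge jointly in law. Their exponential moments are bounded, by Lemma \ref{conc} and \eqref{HS}.

The gas with background $\mu^\flat$ is this gas reweighted by $e^{\int fd\nu}$, where $f$ is $-\beta$ times the logarithmic potential of $\rho_L-D$. This $f$ is smooth and independent of $n$. Hence $\E_{\mu^\flat}F$ converges. Letting $L\to\infty$ in \eqref{chain}, we see that $\E_{\mu_n+\upsilon}F$ converges to a limit depending only on $\beta,\alpha,p$.

By \eqref{HS} and approximation by trigonometric polynomials, all smooth linear statistics converge jointly in law. The weight $e^{C\Re\nu_1}$ of Step 1 and its reciprocal have bounded moments of all orders. So both the convergence and the bound \eqref{HS} pass to the background $\mu_n$. This proves the convergence of the point processes.

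\emph{Step 4: gap probabilities.} Let $I=[-2s,2s]$, and let $0\le\vartheta\le1$ be smooth, equal to $1$ on $[-3s,3s]$ and supported in $[-4s,4s]$. Given the particles $y$ outside $I$, those inside have density proportional to
\[
\prod_{i<j}|x_i-x_j|^\beta\prod_j\Big(|x_j|^{2\alpha}e^{\beta U(x_j)}\prod_y|x_j-y|^{\beta\vartheta(y)}\Big),
\]
where $U(x)=\int\ln|x-y|\,\big((1-\vartheta)\,d\nu-\vartheta\,d\mu_n\big)$, with $\nu$ as in \eqref{Z}. For $x\in I$, the function $(1-\vartheta(y))/(x-y)$ is smooth on $\R\cup\{\infty\}$. By \eqref{HS}, the oscillation of $U$ on $I$ is tight, and so is the number of particles in $[-4s,4s]$.

When both are at most $R$, the normalized conditional density is at most $C_R\prod_j|x_j|^{2\alpha}$. It is at least $1/C_R$ when all $x_j\in(s,3s/2)$. The upper bound shows that the limit process has almost surely no point at $\pm s$, so $P_n(s)\to P(s;p)$. The lower bound shows that $P(s;p)>0$. This completes the proof of Theorem \ref{thm1}.

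\section{Large gap asymptotics}\label{sec:gap}

\subsection{Partition functions on the line}

In case (I), let $\mu$ be a background on $\R$ of mass $n-\kappa+q$, and let $x=L\tan(\theta/2)$. In case (II), let $\mu$ be a background on $\{|x|>s\}$ of mass $n-\kappa$, and let $x=s/\cos\theta$. In the latter case, $Z(\mu)$ is defined by \eqref{Z} with $q=0$ and all $|x_j|>s$. Let $\hat\mu$ be the density in $\theta$, extended evenly in case (II), and put
\[
\ell=\ln(\pi\hat\mu),\qquad\mathcal I=\frac1{2\pi}\int_{\mathbb T}\ell\,d\theta+\mathcal D(\ell),\qquad\mathcal W=\ln Z(\mu)-nf_b-\tfrac12\ln b-(b-1)S(\mu).
\]

\begin{pro}\label{pro4}
Suppose that $\hat\mu$ is regular and $\hat\mu\ge Nr^{-4}$, with $N$ large. Up to $O(1/N)+o(1)$ as $n\to\infty$,
\begin{align}
\mathcal W&=Q\,\mathcal I+\Delta\ln(\pi\mu(0))+m_{b,\alpha}&&\mbox{in case (I)},\label{WI}\\
\mathcal W&=\frac Q2\,\mathcal I+\frac{3Q-1}8\big(\ell(0)+\ell(\pi)\big)+3\chi_b+\frac{1-13Q}{12}\ln2&&\mbox{in case (II)}.\label{WII}
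\end{align}
\end{pro}

\begin{proof}
A M\"obius substitution $x=x(y)$ multiplies the distance between $y_1$ and $y_2$ by $|x'(y_1)x'(y_2)|^{1/2}$. Since $\nu$ in \eqref{Z} has mass $\kappa$, the factors depending on the particles cancel the Jacobian. The remaining factor is $|x'(0)|^{-\Delta}\exp(-(b-1)\int\ln|x'|\,d\mu)$, where the first term is absent in case (II). So $\mathcal W-\Delta\ln(\pi\mu(0))$ in case (I), and $\mathcal W$ in case (II), are invariant. This includes the map to the circle in case (I), and the map $y=s/x$ onto $[-1,1]$ in case (II).

In case (II), let $\nu_y$ be the measure in \eqref{Z} in the variable $y=\cos\theta$, and let $\nu$ be the measure of the gas (II) with $\psi=\hat\mu+\kappa/2\pi$. From $|e^{i\theta}-e^{i\varphi}||e^{i\theta}-e^{-i\varphi}|=2|\cos\theta-\cos\varphi|$, we get
\begin{equation}\label{double}
\frac b2\V(\nu)=b\V(\nu_y)+\sum_j\ln\sin\theta_j+(b-1)\int\ln\sin\theta\,d\mu+\mathrm{const}_n .
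\end{equation}
The second term on the right is the Jacobian, and the third accounts for the change in $S$.

We may therefore apply Proposition \ref{pro2} to $\psi=\hat\mu+\kappa/2\pi$ in both cases. Taylor's formula gives
\[
(b-1)S(\psi)=(b-1)S(\hat\mu)+\frac Q{2\pi}\int\ell+O(1/N).
\]
The function $\ln(\psi/\hat\mu)$ is $O(r^4/N)$ in $\Omega_c$. Pairing it with $a_+$ on $\Gamma_c$ and using \eqref{bmo}, we get $\mathcal D(\ln\psi)=\mathcal D(\ell)+O(1/N)$. This proves \eqref{WI} and \eqref{WII} up to terms independent of $\mu$. We find these terms by taking $\hat\mu$ constant and using the Morris and Selberg integrals \cite[Chapter 4]{Fo}.

In case (I), we have $\pi\hat\mu=(n-\kappa+q)/2$, and on the circle
\[
Z=\frac{(2\pi)^n\,\Gamma(1+nb)}{n!\,\Gamma(1+b)^n}\prod_{j=0}^{n-1}\frac{\Gamma(1+2\alpha+jb)\Gamma(1+jb)}{\Gamma(1+\alpha+jb)^2}.
\]
Stirling's formula gives $\mathcal W=(Q+\Delta)\ln\frac n2+m_{b,\alpha}+o(1)$, which is \eqref{WI}.

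In case (II), we have $\pi\hat\mu=n-\kappa$. On $[-1,1]$, $S=(n-\kappa)(\ln(2n-2\kappa)-1)$ and
\[
Z=\frac{2^{n+bn(n-1)+b(n^2-\kappa^2)}}{n!\,\Gamma(1+b)^n}\prod_{j=0}^{n-1}\frac{\Gamma(1+jb)^2\,\Gamma(1+(j+1)b)}{\Gamma(2+(n+j-1)b)}.
\]
Let $\mathsf G(n)=\sum_{j=1}^n\ln\Gamma(1+jb)$. The logarithm of the product is
\[
2\mathsf G(n-1)+\mathsf G(n)-\mathsf G(2n-2)+\mathsf G(n-2)-\sum_{j=n-1}^{2n-2}\ln(1+jb).
\]
Summing Stirling's formula and using \eqref{chi}, we have
\[
\mathsf G(n)=\frac{bn^2}2\Big(\ln bn-\frac32\Big)+\frac{(b+1)n}2(\ln bn-1)+\frac n2\ln2\pi+\frac{Q+5}{12}\ln n+\frac12\ln2\pi b+\chi_b+o(1).
\]
Substitution gives $\mathcal W=\frac{5Q-1}4\ln n+3\chi_b+\frac{1-13Q}{12}\ln2+o(1)$, which is \eqref{WII}.
\end{proof}

\subsection{The ensemble conditioned on a gap}

Take the standard ensemble, write $X=X_n$, and let $R(z)=\pi\mu_n(z)$. Choose $\sqrt{z^2-s^2}\sim z$, with a cut on $[-s,s]$. Define $R_s$ by requiring that $R_s\sqrt{z^2-s^2}$ be the sum of the principal parts of $R\sqrt{z^2-s^2}$ at $\pm iX$. Then
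\begin{equation}\label{Rs}
R_s=\frac{p_{s,n}(z)}{\sqrt{z^2-s^2}\,(1+z^2/X^2)^{k+1}},\qquad(R_s-R)\sqrt{z^2-s^2}=\frac1{2\pi i}\oint\frac{R(w)\sqrt{w^2-s^2}}{w-z}dw,
\end{equation}
where $\deg p_{s,n}\le2k+1$, and the contour surrounds $[-s,s]$ but not $z$ or $\pm iX$.

Let $\sigma_0=\pi^{-1}\Re(R_s-R)(x+i0)$. It equals $-\mu_n$ on $(-s,s)$, and
\[
\int\frac{\sigma_0(x)}{x-z}dx=i(R_s-R)(z)=O(z^{-2}),\qquad\Im z>0 .
\]
So $\sigma_0$ has mass zero, and its logarithmic potential vanishes for real $|x|\ge s$. The same two properties hold for $\delta_0-\omega$, where $\omega$ is the image of $d\theta/\pi$ under $x=s/\cos\theta$. Put
\[
\sigma=\sigma_0+q(\delta_0-\omega),\qquad\mu_{s}=\pi^{-1}R_s-q\omega\quad\mbox{on }\{|x|>s\}.
\]
On the gap event, $\nu=(\sum_j\delta_{x_j}-\mu_s)+\sigma$, and the two summands do not interact. Hence we have the exact identity
\begin{equation}\label{exact}
P_n(s)=e^{b\V(\sigma)}\,Z(\mu_s)/Z(\mu_n),
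\end{equation}
where $Z(\mu_s)$ belongs to case (II).

Now let $n\to\infty$, with $s$ large and fixed. By \eqref{Rs}, $p_{s,n}$ tends to the polynomial part $p_s$ of $p\sqrt{z^2-s^2}$. Put $N=\gamma s^{2k+1}$, $\varepsilon=s/X$ and $y=\cos\theta$. Then
\begin{equation}\label{hatmu}
\pi\hat\mu_s=\frac{N\,B_n(y)}{(y^2+\varepsilon^2)^{k+1}},\qquad NB_n(y)=y^{2k+1}p_{s,n}(s/y)-q(y^2+\varepsilon^2)^{k+1},
\end{equation}
and $\lim_nB_n(y)=B(y^2)+O(1/s)$ coefficientwise. Thus $|\hat\mu_s|\asymp Nr^{-2k-2}$ in $\Omega_c$, with constants independent of $s$, once $n$ is large. Since $k\ge1$, Proposition \ref{pro4} applies.

By \eqref{Rs}, $|R_s-R|\le C_s/(|x|\sqrt{x^2-s^2})$ for $|x|>s$, uniformly in $n$. By dominated convergence, $\V(\sigma)$ and $S(\mu_s)-S(\mu_n)$ tend to the same expressions formed with $R=p$ and $R_s=p_s/\sqrt{z^2-s^2}$. We keep the notation for these limits and evaluate the three contributions to \eqref{exact}.

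\emph{The energy.} By \eqref{g}, $g+i\Theta=ic_0+i\sum_{j\ge1}c_je^{-ij\varphi}$ is bounded in the upper half plane, and $ig'\sqrt{z^2-s^2}=\sum jc_j\cos j\varphi$ is a polynomial. Hence $R_s=ig'$ there, and the zeros of $g'$ are those of $p_s$. The potential $U(z)=\int\ln|z-x|\,\sigma_0(x)dx$ equals $\Re g-\Im\Theta$ for $\Im z\ge0$. Therefore
\[
\V(\sigma_0)=-\frac1\pi\int_{-s}^sg\,d\Theta=-\frac12\sum_jjc_j^2 .
\]
Also $\V(\delta_0-\omega)=-\int\ln|x|\,d\omega=-\ln2s$. Thus
\begin{equation}\label{energy}
b\V(\sigma)\to-\frac b2\sum_jjc_j^2+2\alpha g(0)-bq^2\ln2s .
\end{equation}

\emph{The entropy.} First let $q=0$, and put $v=\ln|R_s/p|$. The limit of $S(\mu_s)-S(\mu_n)$ is
\[
\int_\R\sigma_0\ln|R_s|\,dx+\frac1\pi\int_\R p\,v\,dx .
\]
Since $U(\pm s)=0$, the first integral is $\sum_{p_s(a)=0}U(a)=\sum_{p_s(a)=0}g(a)-\Xi$, where $\Xi=2\sum\Im\Theta(a)$, summed over the zeros of $p_s$ with $\Im a>0$. For the second, apply Green's formula in the upper half plane to $v=O(|z|^{-2k-2})$ and the harmonic function $\Im\Theta$. The latter vanishes on $\R$ and has vertical derivative $p$ there. The result is $\Xi-S_0(p)$, so $\Xi$ cancels.

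For general $q$, we have $\omega=O(R_s/N)$ on $\{|x|>s\}$. The term $-q\omega$ therefore adds $-q\int\ln R_s\,d\omega+O(1/N)$. Moreover, $R_s=NB(y^2)(1+O(1/s))/(sy^{2k}\sin\theta)$. Hence
\begin{equation}\label{entropy}
\lim_n\big(S(\mu_s)-S(\mu_n)\big)=\sum_{g'(a)=0}g(a)-S_0(p)-q\Big[\ln\frac Ns+L_0+(2k+1)\ln2\Big]+O(1/s).
\end{equation}

\emph{The remaining terms.} Write $\cos^2\theta+\varepsilon^2=|1+\varrho e^{2i\theta}|^2/(4\varrho)$, where $1-\varrho^2\sim4\varepsilon$. The denominator of \eqref{hatmu} contributes $(k+1)\ln4\varrho$ to the mean of $\ell$, and $(k+1)(-\varrho)^j/j$ to its Fourier coefficient of index $2j$. Since $B(0)=1$, we have $2\sum_{j\ge1}(-1)^jL_j=-L_0$. Up to $O(1/s)+o(1)$, it follows that
\begin{gather}
\frac{\mathcal I}2=\frac12\ln N+(k+1)\ln2-\Big(k+\frac12\Big)L_0+\sum_{j\ge1}jL_j^2-(k+1)^2\ln\frac{4s}X,\label{dir}\\
\ell(0)=\ell(\pi)=\ln N+\ln B(1).\label{edge}
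\end{gather}

\subsection{Proofs of Theorems \ref{thm2} and \ref{thm3}}

In \eqref{exact}, use \eqref{WII} for $Z(\mu_s)$ and the definition \eqref{tau} for $Z(\mu_n)$. Up to $O(1/N)+o(1)$, this gives
\begin{align*}
\ln P_n(s)+\ln\tau_n={}&b\V(\sigma)+(b-1)\big(S(\mu_s)-S(\mu_n)+S_0(p)\big)+Q\Big[\frac{\mathcal I}2-(k+1)^2\ln\frac X2-\ln\gamma\Big]\\
&+\frac{3Q-1}8\big(\ell(0)+\ell(\pi)\big)+3\chi_b+\frac{1-13Q}{12}\ln2 .
\end{align*}
Insert \eqref{energy}--\eqref{edge} and $N=\gamma s^{2k+1}$. The terms in $\ln X$ and $S_0(p)$ cancel. If $\mathcal G(s)$ denotes the first five terms on the right of \eqref{main}, we obtain, for all large $s$,
\begin{equation}\label{final}
\limsup_{n\to\infty}\big|\ln P_n(s)+\ln\tau_n-\mathcal G(s)\big|\le C/s .
\end{equation}
By Theorem \ref{thm1}, $\ln P_n(s)$ has a finite limit. So $\ln\tau_n$ is bounded, and its upper and lower limits differ by at most $2C/s$. Since $\tau_n$ does not depend on $s$, it converges. Now \eqref{final} is \eqref{main}, which proves Theorem \ref{thm3} and the first part of Theorem \ref{thm2}.

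To prove \eqref{tauinf}, consider the standard ensemble for $p+t$, and put $L=(t/\gamma)^{1/2k}$. As $t\to\infty$, we have $(p(Lx)+t)/t\to1+x^{2k}$. In the variable $x=L\tan(\theta/2)$, with $\varepsilon=L/X$, it follows that $|\hat\mu_n|\asymp tL\,r^{-2k-2}$ in $\Omega_c$. So \eqref{WI} applies with $N\asymp tL$.

It remains to compute $\mathcal I$. Write $\pi\mu_n=\gamma X^{2k+2}\prod_{j=0}^k|x-a_j|^{2n_j}$, where $a_0=iX$, $n_0=-k-1$ and $n_j=1$ for $j\ge1$. With $\zeta_j=(L+ia_j)/(L-ia_j)$, we have
\[
|x-a_j|\cos\frac\theta2=\frac{|L-ia_j|}2\,|1-\bar\zeta_je^{i\theta}|,\qquad|1-\zeta_i\bar\zeta_j|=\frac{2L\,|a_i-\bar a_j|}{|L-ia_i||L-ia_j|}.
\]
Hence $\mathcal D(\ell)=-\sum_{i,j}n_in_j\ln|1-\zeta_i\bar\zeta_j|$. Since $\sum_jn_j=-1$, the dependence on $L$ cancels in $\mathcal I$:
\[
\mathcal I=\ln(\gamma X^{2k+2})-\sum_{i,j=0}^kn_in_j\ln|a_i-\bar a_j|=(k+1)^2\ln\frac X2+\ln\gamma-\sum_{i,j=1}^k\ln|a_i-\bar a_j|+o(1).
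\]
Together with \eqref{WI} and \eqref{tau}, this gives \eqref{tauinf} and completes the proof of Theorem \ref{thm2}.

\begin{proof}[Proof of Corollary \ref{cor}]
Here $c_1=s^3+ts$, $c_2=0$, $c_3=s^3/3$ and $p_s=4x^3+(t-2s^2)x$. We have $g(0)=\frac23s^3+ts$, and $g=\frac13(2s^2+t)^{3/2}$ at the other two zeros of $p_s$. Further, $B(v)=1-v/2$, so $B(\cos^2\theta)=|1-\varrho e^{2i\theta}|^2/(8\varrho)$ with $\varrho=(1+\sqrt2)^{-2}$. Therefore
\[
L_0=2\ln(1+\sqrt2)-3\ln2,\qquad\sum_{j\ge1}jL_j^2=2\ln(1+\sqrt2)-\tfrac52\ln2 .
\]
Substitute these values and $\gamma=4$ into Theorem \ref{thm3}.
\end{proof}

\end{document}
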